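\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\Ga}{\Gamma}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\title[Global kernels and $S$-duality]
{Global spherical kernels and $S$-duality of Schur indices
with line operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

We prove the $S$-duality conjecture for the Schur index with line
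operators in $\mathcal N=4$ Yang--Mills theory \cite{DGG,GKL,GT},
for every simple gauge algebra and for arbitrary products of
Wilson--'t~Hooft lines. In mathematical terms, the index is a trace
on the spherical double affine Hecke algebra (DAHA), given by a
contour integral. The conjecture says that the duality between the
algebras of a root system and of its dual respects these traces.
We also prove it for the $C^\vee C_n$ algebra, where the duality
acts on the parameters by triality. The method has parallels with
Cherednik's treatment of {\em global} spherical functions and their
Harish-Chandra asymptotics in \cite{C1}.

\subsection{Results and applications}
Let $R$ be a reduced irreducible root system of rank $n$, with Weyl
group $W$. For $0<q<|t|<1$ put
$$
(z)=\prod_{j\ge0}(1-q^jz),\qquad
\Omega(z)=\frac{(z)\,(qz)}{(tz)\,(qz/t)}.
$$
The spherical DAHA $\A$ consists of $q$-difference operators
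$a=\sum_\nu a_\nu(X)\Ga_\nu$, where $\Ga_\nu$ is the shift by a
coweight $\nu$. It contains the symmetric Laurent polynomials
(Wilson lines) and the Macdonald operators ('t~Hooft lines).
Up to a factor that depends only on $n,q,t$, the Schur index with
the insertion of $a$ is the integral over the compact torus
$$
\Tr(a)=\frac1{|W|}\int_{\T}a_0(X)\prod_{\al\in R}\Omega(X^\al)\,dX.
$$
Let $\A'$ and $\Tr'$ be the same objects for $R^\vee$. Cherednik's
duality is an anti-isomorphism $a\mapsto a'$ from $\A$ to $\A'$
which exchanges the two kinds of lines. Our main result,
Theorem \ref{MAIN}, is that
\begin{equation}\label{intro}
\Tr(a)=\Tr'(a')\quad\text{for all } a\in\A.
\end{equation}

This is not obvious even for two lines of minimal charge. For a
minuscule coweight $\mu$ with stabilizer $W_\mu$, it reads
\begin{equation}\label{minus}
\frac1{|W_\mu|}\int_{\T}\prod_{\al\in R}
\Omega\bigl(q^{\frac{|(\al,\mu)|}2}X^\al\bigr)dX
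=\frac1{|W|}\int_{\T'}\Bigl|\sum_{\nu\in W\mu}Y^\nu\Bigr|^2
\prod_{\al\in R}\Omega(Y^{\al^\vee})\,dY.
\end{equation}
For other charges the left-hand side involves the lower
coefficients of the Macdonald operators (monopole bubbling).
Our proof needs no formulas for them.

Long and short roots may carry different parameters $t$. In the
simply-laced case, (\ref{intro}) makes $\Tr$ invariant under the
modular group. For real couplings it gives a unitary equivalence
of the Hilbert spaces attached to the two traces. In the
$C^\vee C_n$ case, already $a=1$ gives an $n$-fold integral with
$W(F_4)$-symmetry.

\subsection{The duality problem}
The action of $S$-duality on Wilson--'t~Hooft lines was described
by Kapustin \cite{Ka}. Indices with such lines were introduced by
Dimofte, Gaiotto and Gukov \cite{DGG} and by Gang, Koh and Lee
\cite{GKL}. The latter paper proposes identities of the type
(\ref{minus}) and tests them on the first terms of the
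$q$-expansions. See \cite{CGS} for the general formalism and
\cite{HO,HLO} for exact evaluations and further tests in classical
types. Gaiotto and Teschner \cite{GT} use the index to quantize the
algebra of lines, and expect dual theories to give unitarily
equivalent quantizations. For $C^\vee C_1$ and $a=1$, our identity
is a special case of van de Bult's transformation \cite{vdB}.

The physical explanation of (\ref{intro}) is the duality wall
$T[G]$ of \cite{GW}, which can be moved into either half of the
three-sphere; see \cite{DGG,GKL2} for $SU(2)$. To make a proof of
it one needs the index of the wall and its properties. For
exceptional groups the wall has no known Lagrangian from which
this index could be computed. We know of no earlier proof of
(\ref{intro}) for all root systems, or for any exceptional one.

\subsection{Our approach}
The Macdonald eigenvalue problem determines its solutions only up
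to periodic factors. In \cite{C1} the preferred solution is the
kernel of the DAHA-Fourier transform on the module generated by the
Gaussian. It is $W$-invariant in each argument, symmetric in the
two, and its leading term at infinity is an explicit $c$-function.

We construct an analogous kernel for $\A$ regarded as a bimodule over
itself. The kernel $S_{\nu,\la}(x,y)$ now has two lattice indices
and is {\em bilinear} in the Harish-Chandra series. The place of
the Gaussian is taken by the vector $\delta_{\nu,0}\Pi(x)$, where
$\Pi$ is one half of the weight in $\Tr$. We show that $S$ is
invariant and self-dual (Theorem \ref{GLOB}). Its asymptotics then
show that it reproduces this vector (Theorem \ref{REPR}). Finally
we apply $a$ to $S$ and integrate over $\T\times\T'$. The two
orders of integration give the two sides of (\ref{intro}).

The bilinear shape of $S$ is suggested by the factorization of
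three-dimensional indices into holomorphic blocks \cite{BDP,BKK}.
The evaluation of an integral of such series by its term at
infinity is as in \cite{CE}, where it is attributed to earlier work
of Etingof--Varchenko and Grinevich--Novikov.

\subsection{The setting of the paper}
We use the untwisted DAHA, since this is the one for which the
duality exchanges $R$ and $R^\vee$; the paper \cite{C1} deals with
the twisted one. Besides standard facts about DAHA, we quote one
theorem: the existence of the self-dual Harish-Chandra series, due
to van Meer and Stokman \cite{MS,vM,St}. Proposition \ref{CONN} is
a part of Stokman's connection formula \cite{St}. We prove it here
because the exact normalization is essential.

The physical terms serve only as a dictionary. For $\mathcal N=4$,
the identification of the algebra of lines with $\A$ is the
$K$-theoretic realization of DAHA \cite{VV}. The $C^\vee C_n$
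algebra is expected to play the same role for the $Sp(2n)$ theory
with four fundamental hypermultiplets and an antisymmetric one.

\section{Double Hecke algebra}

\subsection{Root data}
We treat two cases simultaneously. In both, $R$ and
$R'=\{\al'\mid\al\in R\}$ are root systems in the Euclidean space
$V=\R^n$.
\begin{itemize}
\item[(a)] $R$ is reduced and irreducible, $\al'=\al^\vee$, and
$L,L'$ are the weight lattices of $R,R'$.
\item[(b)] $R=\{\pm e_i\pm e_j\mid i<j\}\cup\{\pm e_i\}$,
$\al'=\al$, and $L=L'=\Z^n$. This is the $C^\vee C_n$ case.
\end{itemize}
Write $\al^\vee=d_\al\al'$. Thus $d_\al=2$ for $\al=\pm e_i$ in
case (b), and $d_\al=1$ otherwise. Let $\al_i$ be the simple roots,
$s_i$ the simple reflections, $w_0$ the longest element of $W$, and
$Q_+=\sum\Z_{\ge0}\al_i$. The vectors $\om_j'$ defined by
$(\al_i,\om_j')=\delta_{ij}$ form a basis of $L'$.

A root with $d_\al=1$ carries one {\em coupling} $k_\al\in\C$,
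constant on $W$-orbits. We put $\ka_\al=k_\al$ and $k'_\al=k_\al$.
The roots with $d_\al=2$ carry four couplings $k_1,\dots,k_4$, and
$$
\ka_\al=k_1+k_2+k_3+k_4-1,\qquad k_1'=\ka_\al/2,\qquad
k_r'=k_1+k_r-k_1'\quad(r>1).
$$
The passage to the dual data $(R',L',L,k')$ is an involution, and
a prime will mark the objects built from them. We assume that
\begin{equation}\label{range}
0<\Re k<1\quad\text{for all couplings and dual couplings } k.
\end{equation}
Let $\rho=\frac12\sum_{\al>0}\ka_\al\al$.

Fix $0<q<1$. For $x,y\in V_\C$ we write
$$
X^\la=q^{(\la,x)}\ \ (\la\in L),\qquad
Y^\nu=q^{(\nu,y)}\ \ (\nu\in L'),
$$
and $X_i=X^{\al_i}$, $Y_i=Y^{\al_i'}$. The compact tori $\T,\T'$
have the character lattices $L,L'$ and correspond to purely
imaginary $x,y$. Their Haar measures $dX,dY$ have mass $1$.
We set $m_\la(x)=\sum_{\eta\in W\la}q^{(\eta,x)}$ and
$(\Ga_\nu f)(x)=f(x+\nu)$.

\subsection{The weights}
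In the next formulas $t=q^k$, and $k$ runs over the one or four
couplings of $\al$; also $d=d_\al$. Put
\begin{gather*}
\nabla_\al(z)=\frac{(z^d)}{\prod_t(tz)},\qquad
\Pi_\al(z)=\frac{(qz^d)}{\prod_t(qz/t)},\qquad
\Omega_\al=\nabla_\al\Pi_\al,\\
A_\al(z)=q^{-\ka_\al/2}\,
\frac{\prod_t(1-tz)}{\prod_{j=0}^{d-1}(1-q^jz^d)}.
\end{gather*}
The first line contains infinite products, and $A_\al$ is rational.
One has $A_\al(0)=q^{-\ka_\al/2}$, $A_\al(\infty)=q^{\ka_\al/2}$
and
\begin{equation}\label{steps}
\begin{aligned}
\nabla_\al(z)A_\al(z)&=q^{-\ka_\al/2}\,\nabla_\al(qz),\\
\Pi_\al(z)A_\al(q^{-1}z^{-1})&=q^{\ka_\al/2}\,\Pi_\al(qz).
\end{aligned}
\end{equation}
These relations show that the function
\begin{equation}\label{Edef}
E_\al(u)=\frac{q^{-\ka_\al u}}{\nabla_\al(q^{-u})\,\Pi_\al(q^u)}
\end{equation}
has period $1$. Let $\nabla_+(x)$, $\Pi_+(x)$ and $E(x)$ be the
products over $\al>0$ of $\nabla_\al(X^\al)$, $\Pi_\al(X^\al)$ and
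$E_\al((\al,x))$. Finally,
\begin{gather*}
\nabla(x)=\nabla_+(x)\nabla_+(-x),\qquad
\Pi(x)=\Pi_+(x)\Pi_+(-x),\\
c_\nu(x)=\prod_{\al\in R}\ \prod_{0\le j<(\al,\nu)}A_\al(q^jX^\al)
\quad\text{for }\nu\in L'.
\end{gather*}

\subsection{The spherical algebra}
Let $\A=e\mathbb He$ be the spherical subalgebra o\mbox{f} the DAHA
$\mathbb H$ of these data. Through the polynomial representation it
is an algebra of $W$-invariant difference operators
$a=\sum_{\nu\in L'}a_\nu(x)\Ga_\nu$. We use the following standard
properties \cite{C2,M,Sa,GKV}.

\smallskip
(F1) The algebra $\A$ is spanned by the elements
$eX_\la Y_\mu e$, which depend holomorphically on the couplings.
Each coefficient $a_\nu$ is an element of $\C[L]$ divided by a
product of {\em distinct} binomials $1-q^jX^{d_\al\al}$, where
$\al>0$ and $j\in\Z$.

(F2) The algebra $\A$ contains $\C[L]^W$ and the commuting
Macdonald operators $D_\mu=\sum_\nu a_{\mu,\nu}\Ga_\nu$, labeled by
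the $W$-orbits in $L'$. Here $\nu$ lies in the convex hull of
$W\mu$ and in $\mu+\Z R'$, and $a_{\mu,\nu}=c_\nu$ for
$\nu\in W\mu$. All $a_{\mu,\nu}$ are polynomials in
$X_1,\dots,X_n$ divided by products of the above binomials. At
$X_1=\dots=X_n=0$ they equal $q^{-(\rho,\nu)}$ if $\nu\in W\mu$,
and $0$ otherwise.

(F3) There is an anti-isomorphism $a\mapsto a'$ from $\A$ onto
$\A'$, which takes $m_\la(x)$ to $D'_\la$ and $D_\mu$ to
$m_\mu(y)$. It matches the spanning sets in (F1). We let $\A'$ act
on functions of $y$.

(F4) The transposition
$a^\dagger=\sum_\nu\nabla^{-1}\Ga_{-\nu}\,a_\nu\nabla$ preserves
$\A$, and $D_\mu^\dagger=D_{-\mu}$.

\smallskip
Let $\A_0\subset\A$ be generated by the $m_\la$ and the $D_\mu$.

\begin{lemma}\label{LOC}
For every $a\in\A$ there is a nonzero $f\in\C[L]^W$ such that
$fa\in\A_0$.
\end{lemma}
\begin{proof}
Let $\mathbb K=\C(L)^W$. We show that $\mathbb K\A_0$ contains every
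$W$-invariant difference operator $a$ with rational coefficients.
Choose $\mu$ of maximal length with $a_\mu\ne0$. Then $a_\mu$ is
invariant under the stabilizer $W_\mu$.

The $\mathbb K$-span of the functions $g(x+\mu)$, $g\in\C[L]^W$, is
a subfield of $\C(L)$. It is fixed by $w\in W$ exactly when
$w\mu=\mu$, so it equals $\C(L)^{W_\mu}$. The coefficient of
$\Ga_\mu$ in $D_\mu g$ is $c_\mu(x)g(x+\mu)$. Hence we can remove
the orbit $W\mu$ from $a$ by subtracting a $\mathbb K$-combination
of the operators $D_\mu g$. This creates only shorter shifts, and we
conclude by induction.
\end{proof}

\subsection{The Schur trace}
By (\ref{range}), the denominators of $\nabla$ and $\Pi$ do not
vanish on $\T$. The function $\nabla$ has the factors
$1-X^{d_\al\al}$, so all $a_\nu\nabla$ are continuous on $\T$ by
(F1). We define
\begin{equation}\label{trace}
\Tr(a)=\frac1{|W|}\int_\T a_0(x)\,\nabla(x)\,\Pi(x)\,dX.
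\end{equation}
Clearly $\Tr(a^\dagger)=\Tr(a)$. The next formula is the expression
of the index as a sum over monopole sectors, as in
\cite{GKL,CGS,GT}. It is needed only for the corollaries.

\begin{proposition}\label{MONO}
Let $r_\nu(a;x)=a_\nu(x)/c_\nu(x)$. For $a,b\in\A$,
$$
\Tr(ab)=\frac1{|W|}\sum_{\nu\in L'}\int_\T
r_\nu(a;x-\tfrac\nu2)\,r_{-\nu}(b;x+\tfrac\nu2)
\prod_{\al\in R}\Omega_\al\bigl(q^{\frac{|(\al,\nu)|}2}X^\al\bigr)dX.
$$
In particular, $\Tr(ab)=\Tr(ba)$.
\end{proposition}
\begin{proof}
We have $(ab)_0=\sum_\nu a_\nu(x)b_{-\nu}(x+\nu)$. Denote the
product over $R$ in the statement by $\Omega_\nu(x)$. By
(\ref{steps}),
$$
\nabla(x)\Pi(x)\,c_\nu(x)\,c_{-\nu}(x+\nu)=\Omega_\nu(x+\tfrac\nu2).
$$
So it suffices to move the $\nu$-th integral from $\Re x=0$ to
$\Re x=-\nu/2$.

Again by (\ref{steps}),
$(a^\dagger)_{-\nu}(x+\nu)=a_\nu(x)c_{-\nu}(x+\nu)/c_\nu(x)$. By (F1)
and (F4), this function has no poles that depend on the couplings.
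Thus the numerator of $a_\nu$ is divisible by that of $c_\nu$, first
for generic couplings and then for all of them. The same holds for
$b_{-\nu}$.

Consequently, the only coupling-dependent poles of the integrand are
those of $\Omega_\nu(x+\nu/2)$. None of them has $\Re x$ on the
segment from $0$ to $-\nu/2$, by (\ref{range}). The remaining poles
of $a_\nu(x)b_{-\nu}(x+\nu)$ are at most double and lie on the
divisors $X^{d_\al\al}=q^j$. They are canceled by the double zeros
of the numerator of $\nabla\Pi$.
\end{proof}

\section{Harish-Chandra series}

In this section and the next, the couplings are generic points of
the real form used in \cite{St}, subject to (\ref{range}). That is,
the $k_\al$ and $k_1,k_3$ are real, and
$\Im k_2=-\Im k_4=\pi/\log q$.

\subsection{The self-dual solution}
Consider the bispectral system
\begin{equation}\label{bisp}
D_\mu\Phi=m_\mu(y)\Phi,\qquad D'_\la\Phi=m_\la(x)\Phi
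\qquad(\mu\in L',\ \la\in L).
\end{equation}
Let $\sigma(x)=\prod_{\al>0}\prod_t(qX^\al/t)$ be the denominator
of $\Pi_+(x)$.

\begin{theorem}[\cite{MS,vM,St}]\label{HC}
System (\ref{bisp}) has a solution
$$
\Phi(x,y)=q^{(x,y)+(\rho,x)+(\rho',y)}\,\phi(x,y)
$$
such that $\sigma(x)\sigma'(y)\phi(x,y)$ is an entire function of
$X_1,\dots,X_n,Y_1,\dots,Y_n$, and
\begin{equation}\label{lead}
\phi|_{X_1=\dots=X_n=0}=\Pi'_+(y),\qquad
\phi|_{Y_1=\dots=Y_n=0}=\Pi_+(x).
\end{equation}
\end{theorem}

By (F2), a nonzero series solution of the first set of equations,
with a lowest term $q^{(y+\rho+\beta,x)}$, $\beta\in Q_+$, satisfies
\begin{equation}\label{reson}
m_\mu(y+\beta)=m_\mu(y)\quad\text{for all }\mu.
\end{equation}
For generic $y$ this forces $\beta=0$, so $\Phi$ is unique. Hence
\begin{equation}\label{sym}
\Phi'(y,x)=\Phi(x,y),\qquad \Phi(-w_0x,-w_0y)=\Phi(x,y).
\end{equation}

The version that covers both of our cases is in \cite{St}, in the
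variables $z=w_0x$ and $\xi=-y$. The uniform denominator used there
also allows poles at $Y^{\al'}=-q^{-j}$ with $d_\al=1$, and likewise
in $x$. These do not occur. Indeed, the residue would be a series
solution with $\beta\ne0$. Then (\ref{reson}) holds along a
component of this divisor, so $y+\beta$ and $s_\al y$ define the
same character of $L'$ there. Taking $\mu$ with $(\al,\mu)=1$, we
get $q^{(\mu,\beta)}=Y^{-\al'}<0$, which is impossible.

For $A_1$, with $X=X_1$ and $Y=Y_1$, the function is
$$
\phi=\frac{(qY)}{(qY/t)}\;{}_2\phi_1(t,tY;qY;q,qX/t).
$$

\begin{lemma}\label{INTER}
For all $a\in\A$ one has $a\Phi=a'\Phi$.
\end{lemma}
\begin{proof}
Operators in $x$ commute with operators in $y$. So (\ref{bisp})
gives the claim for $a\in\A_0$. In general, take $f$ as in
Lemma \ref{LOC}. Then
$fa\Phi=a'f'\Phi=a'f(x)\Phi=f(x)\,a'\Phi$.
\end{proof}

We call a meromorphic function of $(x,y)$ {\em periodic} if it is
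invariant under translations by $L'\times L$. Such functions form a
field $\mathbb F$.

Fix generic $x,y$. The $|W|$ functions $\nu\mapsto\Phi(x+\nu,wy)$ on
$L'$ are then linearly independent. Indeed, along a suitable
dominant ray they are asymptotic to nonzero multiples of
$q^{(\nu,wy+\rho)}$, and these have distinct rates of growth.
We will refer to this as {\em independence}.

\subsection{Reduction to a wall}
Fix $i$, and put
$$
u=(\al_i,x),\qquad v=(\al_i',y),\qquad d=d_{\al_i},\qquad
m(u)=q^{du/2}+q^{-du/2}.
$$
We write $\ka,A,E_i$ for $\ka_{\al_i},A_{\al_i},E_{\al_i}$, and
similarly for the dual objects. The subscript $\perp$ denotes the
projection to the wall $\al_i^\perp$. Note that
$(x,y)=(x_\perp,y_\perp)+duv/2$ and $\rho=\rho_\perp+\ka\al_i/2$.

Let $\mathcal R$ be the ring of formal power series in $X_j,Y_j$
($j\ne i$) whose coefficients are meromorphic functions of $(u,v)$.
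It is stable under shifts, and under $s_i$ acting on $x$ or on $y$.
Consider the solutions of (\ref{bisp}) of the form
\begin{equation}\label{wall}
q^{(x_\perp,y_\perp)+(\rho_\perp,x)+(\rho'_\perp,y)}\,F,
\qquad F\in\mathcal R.
\end{equation}
The four functions $\Phi(x,y)$, $\Phi(x,s_iy)$, $\Phi(s_ix,y)$ and
$\Phi(s_ix,s_iy)$ are such solutions. For them, $F$ converges near
the origin when $(u,v)$ is generic.

\begin{lemma}\label{WALL}
A solution (\ref{wall}) is determined by the constant term $f(u,v)$
of $F$. This term satisfies
\begin{equation}\label{rankone}
Hf=m(v)f,\qquad H'f=m(u)f,
\end{equation}
where
$$
(Hf)(u,v)=A(q^u)f(u+1,v)+A(q^{-u})f(u-1,v)+U(u)f(u,v),
$$
the function $U$ does not depend on $F$, and $H'$ is the dual
operator in $v$.
\end{lemma}
\begin{proof}
For $\mu=-\om_j'$, the equation with $D_\mu$ reads
\begin{equation}\label{Feq}
\sum_\nu a_{\mu,\nu}\,q^{(\rho_\perp,\nu)}\,
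q^{((\nu-\mu)_\perp,y)}\,\Ga_\nu F
=q^{-(\mu_\perp,y)}m_\mu(y)\,F.
\end{equation}
Here $\nu-\mu\in Q'_+$ by (F2). Therefore
$q^{((\nu-\mu)_\perp,y)}$ lies in the maximal ideal of $\mathcal R$,
unless $\nu-\mu\in\Z\al_i'$, when it equals $1$. If $\nu\in W\mu$,
then the constant term of $a_{\mu,\nu}q^{(\rho_\perp,\nu)}$ is the
part of $c_\nu$ that comes from the roots $\pm\al_i$.

Let $j\ne i$. Every $\nu\ne\mu$ in the convex hull has
$(\nu-\mu,\om_j')>0$, whereas $(\al_i',\om_j')=0$. So only
$\nu=\mu$ survives, and modulo the maximal ideal (\ref{Feq}) is
$\Ga_{-\om_j'}F=F$. The shift $\Ga_{-\om'_j}$ fixes $u$ and all
variables of $\mathcal R$ except $X_j$, which it divides by $q$.
Hence the terms of lowest total degree in a nonzero $F$ do not
contain $X_j$. By duality they do not contain $Y_j$. Thus $F\ne0$
implies $f\ne0$.

Let $j=i$. The surviving $\nu$ are $\mu+l\al_i'$ with
$0\le l\le d$. The two extreme ones, $\mu$ and $s_i\mu$, shift $u$
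by $-1$ and $1$. The middle one, present when $d=2$, does not shift
$u$. The constant term of (\ref{Feq}) is therefore the first
equation in (\ref{rankone}). The second follows by duality.
\end{proof}

\subsection{One-dimensional theory}
For two solutions $f,g$ of (\ref{rankone}), let
$$
C_u(f,g)=f(u,v)g(u+1,v)-g(u,v)f(u+1,v),
$$
and define $C_v(f,g)$ in the same way with the shift of $v$. Put
$$
s(u)=q^{du/2}-q^{-du/2},\qquad
\Delta(u)=\nabla_{\al_i}(q^u)\nabla_{\al_i}(q^{-u}).
$$

\begin{lemma}\label{WRON}
The two expressions
\begin{equation}\label{form}
\begin{aligned}
\lan f,g\ran&=\frac{\Delta'(v)}{s(v)}\,\Delta(u)A(q^u)\,C_u(f,g)\\
&=\frac{\Delta(u)}{s(u)}\,\Delta'(v)A'(q^v)\,C_v(f,g)
\end{aligned}
\end{equation}
coincide, and they have period $1$ in $u$ and in $v$.
\end{lemma}
\begin{proof}
Since $H$ and $H'$ commute, we have
$H(m(u)f)=HH'f=H'(m(v)f)$. Eliminate $f(u-1,v)$ and $f(u,v-1)$ from
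this relation by means of (\ref{rankone}), and use
$m(u+1)-m(u-1)=s(1)s(u)$. The result is
$$
A(q^u)s(u)f(u+1,v)-A'(q^v)s(v)f(u,v+1)=r(u,v)f(u,v),
$$
with $r$ independent of $f$. Hence
$A(q^u)s(u)C_u=A'(q^v)s(v)C_v$, which is (\ref{form}).

The first equation in (\ref{rankone}) gives
$A(q^u)C_u(u,v)=A(q^{-u})C_u(u-1,v)$. By (\ref{steps}),
$\Delta(u)A(q^{-u})=\Delta(u-1)A(q^{u-1})$. So the first expression
has period $1$ in $u$. Likewise the second has period $1$ in $v$.
\end{proof}

\begin{proposition}\label{CONN}
There is a meromorphic function $G_i(u,v)$, of period $1$ in each
variable, such that
\begin{equation}\label{conn}
\Phi(s_ix,s_iy)=\frac{E'_i(v)}{E_i(-u)}\,\Phi(x,y)
+G_i(u,v)\,\Phi(x,s_iy).
\end{equation}
\end{proposition}
\begin{proof}
Let $f$ be the constant term attached to $\Phi(x,y)$. The constant
terms of our four solutions are $f_{\pm\pm}=f(\pm u,\pm v)$. By
(\ref{lead}),
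$$
f(u,v)=q^{(duv+\ka u+\ka'v)/2}
\bigl(\Pi'_{\al_i'}(q^v)+O(q^u)\bigr)\quad\text{as }\Re u\to+\infty.
$$
It follows that
$$
A(q^u)\,C_u(f_{++},f_{+-})\sim
-q^{\ka u}\,s(v)\,\Pi'_{\al_i'}(q^v)\,\Pi'_{\al_i'}(q^{-v}).
$$
Also $q^{\ka u}E_i(u)\Delta(u)=\nabla_{\al_i}(q^u)/\Pi_{\al_i}(q^u)$
tends to $1$. The function $E_i(u)\lan f_{++},f_{+-}\ran$ has period
$1$ in $u$, so it equals its limit. In view of (\ref{Edef}), this
gives the first of the formulas
\begin{align*}
\lan f_{++},f_{+-}\ran&=\frac{-1}{E_i(u)\,E_i'(v)\,E_i'(-v)},\\
\lan f_{++},f_{-+}\ran&=\frac{-1}{E'_i(v)\,E_i(u)\,E_i(-u)}.
\end{align*}
The second is its dual, by Lemma \ref{WRON}. Replace $v$ by $-v$ in
the second formula. Since $\Delta'(v)/s(v)$ is odd, we obtain
$$
\lan f_{+-},f_{--}\ran=\frac{1}{E'_i(-v)\,E_i(u)\,E_i(-u)}.
$$

Now use the determinant identity
$$
\lan f_{++},f_{+-}\ran f_{--}+\lan f_{+-},f_{--}\ran f_{++}
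+\lan f_{--},f_{++}\ran f_{+-}=0.
$$
It expresses $f_{--}$ through $f_{++}$ and $f_{+-}$ with periodic
coefficients, and the coefficient of $f_{++}$ is $E_i'(v)/E_i(-u)$.
With the resulting $G_i$, the two sides of (\ref{conn}) are
solutions of the form (\ref{wall}) with the same constant term.
They coincide by Lemma \ref{WALL}.
\end{proof}

\section{The global kernel}

\subsection{Invariance and self-duality}
For $\nu\in L'$ and $\la\in L$, we define
\begin{equation}\label{kernel}
S_{\nu,\la}(x,y)=\sum_{w\in W}E'(wy)\,
\Phi\bigl(x+\nu,w(y+\la)\bigr)\,\Phi(-x,wy).
\end{equation}
The term with $w=1$ is
\begin{equation}\label{term}
q^{(\nu,\la)+(\rho,\nu)+(\rho',\la)}\,X^\la Y^\nu\,
\frac{\phi(x+\nu,y+\la)\,\phi(-x,y)}{\nabla'_+(-y)\,\Pi'_+(y)}.
\end{equation}
The non-integral powers have canceled, and likewise in the other
terms. So $S_{\nu,\la}$ is a meromorphic function on the product of
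the complexified tori.

\begin{theorem}\label{GLOB}
(i) For $w\in W$,
$$
S_{w\nu,\la}(wx,y)=S_{\nu,\la}(x,y)=S_{\nu,w\la}(x,wy).
$$

(ii) The kernel is self-dual:
$S_{\nu,\la}(x,y)=S'_{\la,\nu}(y,x)$.
\end{theorem}
\begin{proof}
(i) The second equality is clear. We prove the first for $w=s_i$.
Group the terms of (\ref{kernel}) into pairs $\{g,s_ig\}$. After
replacing $(y,\la)$ by $(gy,g\la)$, it suffices to treat the pair
$\{1,s_i\}$.

Since $s_i$ permutes the positive roots other than $\al_i$, the
ratio $E'(y)/E_i'(v)$ is $s_i$-invariant. Up to this factor, the sum
of the two terms is
\begin{equation}\label{pair}
\mathbf F(x+\nu,y+\la)^{\mathrm t}\;\mathbf E\;\mathbf F(-x,y),
\end{equation}
where
$$
\mathbf F(x,y)=\begin{pmatrix}\Phi(x,y)\\ \Phi(x,s_iy)\end{pmatrix},
\qquad
\mathbf E=\begin{pmatrix}E_i'(v)&0\\0&E_i'(-v)\end{pmatrix}.
$$
By (\ref{conn}), $\mathbf F(s_ix,y)=M(u)\mathbf F(x,y)$ with the
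periodic matrix
$$
M(u)=\begin{pmatrix}G_i(u,-v)&E_i'(-v)/E_i(-u)\\
E_i'(v)/E_i(-u)&G_i(u,v)\end{pmatrix}.
$$
The matrix $\mathbf EM(u)$ is symmetric. Moreover, $M(u)M(-u)=1$ by
$s_i^2=1$ and independence. The substitution
$(x,\nu)\mapsto(s_ix,s_i\nu)$ replaces $\mathbf E$ in (\ref{pair})
by
$$
M(u)^{\mathrm t}\,\mathbf E\,M(-u)=\mathbf E\,M(u)M(-u)=\mathbf E.
$$

(ii) For $g,h\in W$, abbreviate
$$
[g,h]=\Phi\bigl(g(x+\nu),h(y+\la)\bigr),\qquad
\{g,h\}=\Phi(-gx,hy).
$$
Then $S_{\nu,\la}(x,y)=\sum_wE'(wy)[1,w]\{1,w\}$. By (\ref{sym}),
$$
S'_{\la,\nu}(y,x)=\sum_wE(wx)\,[w,1]\,\{w_0w,w_0\}.
$$

Formula (\ref{conn}) expresses $[s_ig,h]$ through $[g,h]$ and
$[g,s_ih]$, with coefficients in $\mathbb F$ that do not depend on
$\nu,\la$. Following a reduced decomposition of $g$, we see that
$[g,h]$ is such a combination of the $[1,ph]$ with $p\le g^{-1}$ in
the Bruhat order. The same holds for $\{g,h\}$.

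Thus $[w,1]$ involves only $[1,g]$ with $g\le w^{-1}$. Right
multiplication by $w_0$ reverses the Bruhat order, so
$\{w_0w,w_0\}$ involves only $\{1,h\}$ with $h\ge w^{-1}$. We obtain
\begin{equation}\label{expand}
S'_{\la,\nu}(y,x)=\sum_{g,h\in W}N_{g,h}(x,y)\,[1,g]\,\{1,h\},
\end{equation}
where $N_{g,h}\in\mathbb F$, and $N_{g,h}=0$ unless $g\le h$.

Only $w=1$ contributes to $N_{1,1}$. Hence $N_{1,1}$ is $E(x)$ times
the coefficient of $\{1,1\}$ in $\{w_0,w_0\}$. To reach $\{1,1\}$,
one must take the first term of (\ref{conn}) at every step of a
reduced decomposition of $w_0$. Each positive root then occurs once.
The first argument of $\Phi$ is $-x$ here, so the coefficient is
$E'(y)/E(x)$. Therefore $N_{1,1}=E'(y)$.

The coefficients in (\ref{expand}) are unique. To see this, let $x$
and $x+\nu$ run separately over a generic coset of $L'$, and apply
independence twice. By part (i) for the dual data, the left-hand
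side of (\ref{expand}) is unchanged under
$(y,\la)\mapsto(wy,w\la)$. Consequently,
$$
N_{gw,hw}(x,y)=N_{g,h}(x,wy).
$$
Taking $w=w_0$, we find that $N_{g,h}\ne0$ requires $g\ge h$ as well
as $g\le h$. So the matrix $N$ is diagonal, and
$N_{w,w}(x,y)=N_{1,1}(x,wy)=E'(wy)$. This proves (ii).
\end{proof}

\subsection{The reproducing formula}
\begin{theorem}\label{REPR}
The function $S_{\nu,0}(x,y)\nabla'(y)$ is continuous on
$\T\times\T'$, and
\begin{equation}\label{repr}
\frac1{|W|}\int_{\T'}S_{\nu,0}(x,y)\,\nabla'(y)\,dY
=\delta_{\nu,0}\,\Pi(x).
\end{equation}
\end{theorem}
\begin{proof}
By (\ref{term}), we have
$S_{\nu,0}(x,y)\nabla'(y)=\sum_wI_\nu(x,wy)$, where
$$
I_\nu(x,y)=q^{(\rho,\nu)}\,Y^\nu\;
\frac{\nabla'_+(y)}{\Pi'_+(y)}\;\phi(x+\nu,y)\,\phi(-x,y).
$$
Let $x\in\T$. Condition (\ref{range}) says that $q<|t|<1$ for all
parameters and their duals. Hence $\sigma(x+\nu)\sigma(-x)\ne0$.
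For the same reason, $\sigma'$, $\nabla'_+$ and $\Pi'_+$ are
holomorphic near the closed polydisc $|Y_1|,\dots,|Y_n|\le1$, and
$\sigma'$ and $\Pi_+'$ have no zeros in it.

By Theorem \ref{HC}, the function $Y^{-\nu}I_\nu$ is therefore
holomorphic near this polydisc, and continuous in $x$. This gives
the first claim. It also shows that the left-hand side of
(\ref{repr}) is the constant term of $I_\nu$, which is $Y^\nu$ times
a series in the monomials $Y^\gamma$, $\gamma\in Q'_+$.

By Theorem \ref{GLOB}(i), we may assume that $\nu$ is dominant. If
$\nu\ne0$, then $\nu+\gamma\ne0$ for all $\gamma\in Q'_+$, and the
constant term vanishes. If $\nu=0$, it is the value of $I_0$ at the
center of the polydisc. By (\ref{lead}), this value is
$\Pi_+(x)\Pi_+(-x)=\Pi(x)$.
\end{proof}

\section{Duality of the traces}

\subsection{The main theorem}
\begin{theorem}\label{MAIN}
In cases (a) and (b), for all couplings satisfying (\ref{range})
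and all $a\in\A$,
$$
\Tr(a)=\Tr'(a').
$$
\end{theorem}
\begin{proof}
For the spanning elements in (F1), both sides are holomorphic on the
convex domain (\ref{range}). So it is enough to take the couplings
as in Sections 2 and 3.

Let $a=\sum_\nu a_\nu(x)\Ga_\nu$ and
$a'=\sum_\la a'_\la(y)\Ga_\la$. Consider
$$
K(x,y)=\sum_{w\in W}E'(wy)\,(a\Phi)(x,wy)\,\Phi(-x,wy)
=\sum_\nu a_\nu(x)\,S_{\nu,0}(x,y).
$$
By Lemma \ref{INTER} and the $W$-invariance of $a'$,
$$
(a\Phi)(x,wy)=\sum_\la a'_\la(y)\,\Phi\bigl(x,w(y+\la)\bigr).
$$
Together with Theorem \ref{GLOB}(ii), this gives
$$
K(x,y)=\sum_\la a'_\la(y)\,S_{0,\la}(x,y)
=\sum_\la a'_\la(y)\,S'_{\la,0}(y,x).
$$

The function $K(x,y)\nabla(x)\nabla'(y)$ is continuous on
$\T\times\T'$, since all $a_\nu\nabla$ and $S_{\nu,0}\nabla'$ are.
Let $J$ be its integral, divided by $|W|^2$. Using the first
expression for $K$ and integrating first over $\T'$, we get from
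(\ref{repr})
$$
J=\frac1{|W|}\int_\T a_0(x)\nabla(x)\Pi(x)\,dX=\Tr(a).
$$
Using the last expression, integrating first over $\T$ and applying
(\ref{repr}) for the dual data, we get $J=\Tr'(a')$.
\end{proof}

\subsection{Applications}
The $S$-transformation of the algebra of lines is the isomorphism
$$
\mathsf S:\A\to\A',\qquad \mathsf S(a)=(a^\dagger)'.
$$
It takes $m_\la$ to $D'_\la$ and $D_\mu$ to $m_{-\mu}$. Theorem
\ref{MAIN} gives $\Tr'\circ\,\mathsf S=\Tr$. In particular, all
correlators of 't~Hooft lines can be computed.

\begin{corollary}\label{HOOFT}
For arbitrary $\mu_1,\dots,\mu_p\in L'$,
$$
\Tr(D_{\mu_1}\cdots D_{\mu_p})=\frac1{|W|}\int_{\T'}
m_{\mu_1}(y)\cdots m_{\mu_p}(y)
\prod_{\al\in R}\Omega'_{\al'}(Y^{\al'})\,dY.\qed
$$
\end{corollary}

For a minuscule coweight $\mu$ in case (a), one has
$D_\mu=\sum_{\nu\in W\mu}c_\nu\Ga_\nu$. Evaluating
$\Tr(D_\mu D_{-\mu})$ by Proposition \ref{MONO}, we arrive at
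(\ref{minus}).

\smallskip
{\bf Gaussians.} Let $R$ be simply-laced, so that $\A'=\A$.
Conjugation by the Gaussian $q^{(x,x)/2}$ is an automorphism of
$\A$. Together with $\mathsf S$ it generates the action of the
modular group \cite{C2}. This conjugation does not change $a_0$,
which gives the following.

\begin{corollary}
In the simply-laced case, $\Tr$ is invariant under the modular
group.\qed
\end{corollary}

{\bf Hilbert spaces.} Let all couplings be real. Put
$$
\bar a=\sum_\nu\overline{a_\nu(-\bar x)}\;\Ga_{-\nu}.
$$
This is an antilinear automorphism of $\A$, composed of complex
conjugation and the diagram automorphism $-w_0$. One has
$\bar m_\la=m_{-\la}$ and $\bar D_\mu=D_{-\mu}$.

\begin{corollary}
For real couplings, the form $\Tr(a\bar b)$ on $\A$ is positive
definite. The map $\mathsf S$ extends to a unitary operator between
the completions of $\A$ and $\A'$. It intertwines the left and the
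right multiplications.
\end{corollary}
\begin{proof}
On $\T$ we have
$r_{-\nu}(\bar a;x+\nu/2)=\overline{r_\nu(a;x-\nu/2)}$. The weights
in Proposition \ref{MONO} are positive almost everywhere, because
the factors of $\al$ and $-\al$ are complex conjugate. This proves
positivity.

The map $\mathsf S$ commutes with the bar on the generators of
$\A_0$. Since $\A'$ has no zero divisors, Lemma \ref{LOC} extends
this to $\A$. Now Theorem \ref{MAIN} shows that the isomorphism
$\mathsf S$ is isometric.
\end{proof}

{\bf Triality.} Let $\theta(z)=(z)(q/z)$. As usual, the signs $\pm$
indicate the product over all their choices.

\begin{corollary}
Let $q<|t|<1$, and let $\xi\in\C^4$ have real part of Euclidean norm
less than $1/2$. Then the integral
$$
\int_{|z_1|=\dots=|z_n|=1}\
\prod_{i<j}\frac{\theta(z_i^{\pm1}z_j^{\pm1})}
{\theta(tz_i^{\pm1}z_j^{\pm1})}\
\prod_{i=1}^n\frac{\theta(z_i^{\pm2})}
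{\prod_{r=1}^4\theta(q^{1/2+\xi_r}z_i^{\pm1})}\,\frac{dz_i}{z_i}
$$
is invariant under the Weyl group of type $F_4$ acting on $\xi$.
\end{corollary}
\begin{proof}
Up to a constant, this is $\Tr(1)$ in case (b) with
$k_r=1/2+\xi_r$. The integrand is invariant under signed
permutations of the $\xi_r$. The passage to the dual couplings acts
on $\xi$ as the reflection along $(1,-1,-1,-1)$. These maps generate
$W(F_4)$.
\end{proof}

\smallskip
{\bf Discussion.}
Theorems \ref{GLOB} and \ref{REPR} are the properties expected of
the index of the wall $T[G]$, with $\nu,\la$ as the background
fluxes. In that language, self-duality is mirror symmetry, and
(\ref{repr}) says that the wall turns the half-index of one theory
into that of the dual theory. Thus (\ref{kernel}) is a natural
candidate for this index for every $G$. We have neither used nor
claimed this identification.

All our results concern the Schur index. Its weight is an elliptic
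function, and the periodic factor $E$ in the kernel is essentially
the inverse of one half of this weight. The full superconformal
index involves elliptic gamma functions and two further parameters.
Its conjectural duality between the types $B_n$ and $C_n$
\cite{GPRR,SV} does not follow from the present argument.

\end{document}
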